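\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\labelenumi}{{\rm (\arabic{enumi})}}

\title{Classification of Enriques-Fano $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the normal $3$-folds $X\subset\PP^N$, other than cones, which have a smooth Enriques surface as a hyperplane section. No assumption is made on the singularities. Apart from the terminal ones of genus $6$, which are specializations of a $3$-fold found by Fano, they are linear projections of quotients of explicit del Pezzo $3$-folds of degree $4$, $6$ or $8$ by an involution, and we describe the projections that occur. It follows that the genus of $X$ takes exactly the values $6,7,8,9,10,12,13,16,17$. The examples of genus $12$ and $16$ are new.
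\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\mathbb C$. A normal $3$-fold $X\subset \PP^N$ is {\em Enriques-Fano} if one of its hyperplane sections $S$ is a smooth Enriques surface and $X$ is not a cone over $S$. Its {\em genus} $g$ is defined by $\deg X=2g-2$.

Fano \cite{Fano} claimed a classification of these $3$-folds in 1938, but his proof has gaps (cf.~\cite{CM}) and his list is incomplete. Bayle \cite{Bayle} and Sano \cite{Sano} classified those with terminal cyclic quotient singularities, and Minagawa \cite{Minagawa} showed that every terminal one is a specialization of these. In general the singularities are canonical (Cheltsov \cite{Cheltsov}). Prokhorov \cite{Prokhorov} and Knutsen-Lopez-Mu\~noz \cite{KLM} proved that $g\le 17$ and gave non-terminal examples of genus $9$, $13$ and $17$. Ciliberto-Dedieu-Galati-Knutsen \cite{CDGK} determined the polarized surfaces $S$ that can occur when $S$ contains no $(-2)$-curve. The genera known to occur were $6,\dots,10,13$ and $17$ (cf.~\cite{Martello}), and the classification in the non-terminal case has remained open. Nasu records this problem in his study of curves on these $3$-folds \cite[Remark~2.4]{Nasu}.

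We solve it by showing that, with one classical exception, all Enriques-Fano $3$-folds come from a single construction. On a Hirzebruch surface $\FF_n$, let $e$ be a fiber and $s$ a section with $s^2=-n$.

\begin{dfn}\label{dfn:datum}
A {\em del Pezzo datum} consists of a projective $3$-fold $V$, an involution $\sigma$ of $V$, an invariant $K3$ surface $M_0\in|-K_V|$ with at most Du Val singularities on which $\sigma$ has no fixed point, and a divisor $D\ge0$ on the minimal resolution $S$ of $S_0:=M_0/\sigma$. We require one of the following.
\begin{itemize}
\item[(I)] $V=(Q_1=Q_2=0)\subset\PP^5$ and $M_0=V\cap(Q_3=0)$, where
\begin{equation}\label{eqn:quadrics}
Q_i=q_i(x_0,x_1,x_2)+q_i'(x_3,x_4,x_5)
\end{equation}
are quadrics and $\sigma$ changes the signs of $x_3,x_4,x_5$. Each singular point of $M_0$ is of type $A_1$ or $A_2$ and is a singular point of $V$.
\item[(II)] $M_0$ is smooth, and $V$ is
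\begin{itemize}
\item[(a)] $\PP(\OO_T\oplus\OO_T(-K_T))$, where $T=\FF_0$ or $\FF_2$; or
\item[(b)] the same bundle, where $T$ is the blow-up of $\FF_0$ or $\FF_2$ at two distinct points, not lying on $s$ in the case of $\FF_2$; or
\item[(c)] $\PP^1\times\FF_0$, $\PP^1\times\FF_2$, or $\PP(\mathcal F)$, where $\mathcal F$ is the unique non-split extension of $\OO(-s-e)$ by $\OO(s+e)$ on $\FF_2$.
\end{itemize}
\end{itemize}
Put $Z:=V/\sigma$. The {\em polarization} of the datum is $H:=S_0|_S-D\in\Pic S$. Its {\em projection} is the image of $Z$ under the rational map defined by the sections of $\OO_Z(S_0)$ whose pull-backs to $S$ vanish on $D$.
\end{dfn}

In every case $-K_V\sim2A$ for a nef and big Cartier divisor $A$. The degree $d:=A^3$ is $4$ in (I), $8$ in (a), and $6$ in (b) and (c). We can now state the classification.

\begin{thm}\label{thm:main1}
\begin{enumerate}
\item Let $X\subset\PP^g$ be a linearly normal Enriques-Fano $3$-fold of genus $g$. Then $X$ is the projection of a del Pezzo datum with very ample polarization, or $g=6$ and $X$ has terminal singularities. In the latter case $X$ is a specialization of Fano's $3$-fold of genus $6$, the quotient of $(1,1)\cap(1,1)\cap(1,1)\subset\PP^3\times\PP^3$ by an involution.
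\item Conversely, take any del Pezzo datum whose polarization $H$ is very ample, with $H^2=2g-2$. Its projection is a $3$-fold $X\subset\PP^g$ which is birational to $Z$, is not a cone, and has $(S,H)$ as a hyperplane section. If $S\subset\PP^{g-1}$ is projectively normal, which is always true for $g\ge7$, then $X$ is projectively normal and hence Enriques-Fano.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:genus}
An Enriques-Fano $3$-fold of genus $g$ exists if and only if
$$
g\in\{6,7,8,9,10,12,13,16,17\}.
$$
The one of genus $16$ is unique up to isomorphism.
\end{cor}

The case $D=0$ contains Fano's $3$-folds of genus $9$ and $13$ and the two examples of Prokhorov. The divisor $D$ always has degree $A.D\le4$ (Remark~\ref{rmk:small}), and for $g\ge11$ the possibilities are listed in Table~\ref{table:large}. The new genera $12$ and $16$ occur only when $S$ contains a $(-2)$-curve (Examples~\ref{ex:16} and~\ref{ex:12}). Theorem~\ref{thm:main1} is deduced from the next result on the canonical double cover $Y$ of $X$.

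\begin{thm}\label{thm:main2}
Let $X$ be an Enriques-Fano $3$-fold, and assume that $X$ is not terminal if $g=6$. Then there is a projective $3$-fold $V$ with canonical singularities and an involution such that
\begin{enumerate}
\item $-K_V\sim2A$, where $A$ is a nef Cartier divisor with $A^3\in\{4,6,8\}$, and
\item a subsystem of $|-K_V|$ defines an equivariant birational map from $V$ onto the anticanonically embedded $Y$.
\end{enumerate}
\end{thm}

The proof starts from the method of Prokhorov \cite[\S5]{Prokhorov}. He runs an equivariant minimal model program for the hyperplane sections of $Y$ through a non-terminal point, reaches a quadric fibration or a $\PP^1$-bundle, and uses it to bound $g$. We add two observations. The holomorphic Lefschetz formula forces the canonical class of a suitable end product to be divisible by $2$, and the very ampleness of $H$ forces the anticanonical class to be nef. We also find a linear system which brings the terminal case into the same argument. The construction in Theorem~\ref{thm:main1}~(2), which blows up a curve on $S$, goes back to \cite{KLM} and \cite[\S4]{CDGK}.

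Section~\ref{sect:prelim} collects what we need on Enriques surfaces, Enriques-Fano $3$-folds and contractions. Theorem~\ref{thm:main2} is proved in \S\ref{sect:models}, and Theorem~\ref{thm:main1} in \S\ref{sect:classification}. Section~\ref{sect:genus} contains the new examples and the proof of Corollary~\ref{cor:genus}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Enriques surfaces}

Let $S$ be an Enriques surface, $\pi:M\to S$ its $K3$ cover and $\sigma$ the covering involution. The invariant classes in $\Pic M$ are the pull-backs from $S$, so their squares are divisible by $4$. An involution of a projective scheme with $\chi(\OO)=1$ has a fixed point. Hence $M$ contains no invariant tree of smooth rational curves.

For a nef and big divisor $L$ on $S$, let $\phi(L)$ be the minimum of $L.E$ over the classes $E$ with $E^2=0$ and $L.E>0$. It is attained by a half pencil. An ample divisor $H$ is very ample if and only if $\phi(H)\ge3$, and then $H^2\ge10$. The system $|L|$ is free if $\phi(L)\ge2$. For these facts see \cite{CD}. A very ample $H$ with $H^2\ge12$ embeds $S$ as a projectively normal surface \cite[Theorem~1.1]{GLM}.

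\begin{lem}\label{lem:K3}
Let $L$ be a nef and big divisor on $S$.
\begin{enumerate}
\item $|\pi^*L|$ is free, and $h^0(M,\pi^*L)=L^2+2$.
\item If $L^2\ge4$ and $\phi(L)\ge2$, then the section ring of $\pi^*L$ is generated in degree $1$.
\item If moreover $L^2=4$, then the image of $M$ in $\PP^5$ is a complete intersection of three quadrics of the form \eqref{eqn:quadrics}, and $\sigma$ acts as in {\rm (I)}.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{SD}, a nef and big complete linear system with base points on a $K3$ surface has the form
\begin{equation}\label{eqn:SD}
|a\Phi|+\Gamma,\qquad \Phi.\Gamma=1,
\end{equation}
where $\Phi$ is an elliptic curve and $\Gamma$ is a smooth rational curve. For $|\pi^*L|$ the curve $\Gamma$ would be invariant. This proves (1).

If (2) fails, then either $\pi^*L$ is twice a class of square $2$, or $\Phi.\pi^*L=2$ for an elliptic curve $\Phi$ \cite[Theorems~5.2 and 6.1]{SD}. The first case is impossible because that class would be invariant. If (2) holds, $L^2=4$ and the image is not cut out by quadrics, then $\Phi.\pi^*L=3$ for an elliptic curve $\Phi$ \cite[Theorem~7.2]{SD}. In both cases the class of $\Phi$ is not invariant, since $\phi(L)\ge2$. Thus $\Phi+\sigma\Phi=\pi^*N$ with $N^2\ge2$ and $N.L=\Phi.\pi^*L$. The Hodge index theorem gives $N.L\ge3$, which proves (2). If $N.L=3$ and $L^2=4$, it gives $N^2=2$. Then $(L-N)^2=0$ and $L.(L-N)=1$, a contradiction.

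Finally, for $L^2=4$ the two eigenspaces of $H^0(\pi^*L)$ have dimension $3$. Their tensor product surjects onto $H^0(S,2L+K_S)$, which has dimension $9$. So all three quadrics are invariant.
\end{proof}

\begin{lem}\label{lem:halving}
Let $H$, $D$, $A$ be divisors on $S$ with $H$ very ample, $D\ge0$ and $H+D\equiv2A$.
\begin{enumerate}
\item If $C$ is an irreducible curve with $A.C<0$, then $2C\le D$.
\item If $E$ is nef, $E^2=0$ and $A.E=2$, then $D.E\le1$. In particular $C.E=0$ for every $C$ as in {\rm (1)}.
\item There is a divisor $N\ge0$ such that $2N\le D$ and $A-N$ is nef. For every such $N$ we have $(A-N)^2\ge4$ and $\phi(A-N)\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $D.C\le-3$ and $C^2\ge-2$. Part (2) follows from $H.E\ge3$. For (3), replace $(A,D)$ by $(A-C,D-2C)$ as long as there is a curve $C$ as in (1). When $A$ is nef, we have $4A^2\ge H^2\ge10$, and $2A.E\ge H.E\ge3$ for every half pencil $E$. Since $A^2$ is even, the assertion follows.
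\end{proof}

\subsection{Enriques-Fano $3$-folds}

Let $X$ be an Enriques-Fano $3$-fold, $S$ a smooth hyperplane section and $H=\OO_S(1)$. The singularities of $X$ are isolated. They are canonical, and $K_X+S$ has order $2$ in the class group (\cite{Cheltsov}; see \cite[\S2]{Prokhorov}). Let $\pi:Y\to X$ be the associated double cover and $\sigma$ its involution. Then $Y$ is a Fano $3$-fold with isolated canonical Gorenstein singularities, $M:=\pi^{-1}(S)\in|-K_Y|$ is the $K3$ cover of $S$, and $h^0(X,\OO_X(1))=g+1$. By Lemma~\ref{lem:K3}~(2) and Kawamata-Viehweg vanishing, the anticanonical ring of $Y$ is generated in degree $1$, so $-K_Y$ is very ample. Also $Y$ is rationally connected \cite{Zhang}.

Let $\Omega$ be a rational $3$-form on $Y$ with divisor $-M$. It is anti-invariant, because its residue on $M$ is.

\begin{thm}[{\cite{Bayle,Sano,Minagawa,JR}}]\label{thm:terminal}
Let $Y$ be a Fano $3$-fold with terminal Gorenstein singularities and $(-K_Y)^3=4g-4\ge20$. Let $\sigma$ be an involution acting freely on a smooth member of $|-K_Y|$. Then $Y/\sigma$ is terminal, and $(Y,\sigma)$ has an equivariant smoothing whose general fiber $Y_t$ appears in Table~\ref{table:smooth}. Moreover $\Pic Y\simeq\Pic Y_t$, compatibly with the involutions, canonical classes and intersection numbers.
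\end{thm}

\begin{table}[h]
\caption{Smooth canonical covers with $g\ge6$ ($S_n$ is a del Pezzo surface of degree $n$)}\label{table:smooth}
\begin{tabular}{|c|l|}
\hline
$g$ & $Y_t$\\ \hline
$6$ & $(1,1)\cap(1,1)\cap(1,1)\subset\PP^3\times\PP^3$\\
$7$ & $\PP^1\times S_4$, or $(1,1,1,1)\subset(\PP^1)^4$\\
$8$ & a quadric cone in $\PP^4$ blown up at its vertex and an elliptic quartic\\
$9$ & $(2)\cap(2)\subset\PP^5$\\
$10$ & $\PP^1\times S_6$\\
$13$ & $(\PP^1)^3$\\ \hline
\end{tabular}
\end{table}

\begin{proof}
Let $G$ be a divisor over a fixed point, with discrepancy $a=\operatorname{ord}_G\Omega\ge1$. The corresponding divisor over $Y/\sigma$ has discrepancy $(a-1)/2$ if $\sigma$ fixes $G$ pointwise, and $a$ otherwise. In the first case $a$ is even, because $\Omega$ is anti-invariant. So $Y/\sigma$ is terminal. It has a $\mathbb Q$-smoothing \cite[Main Theorem~2]{Minagawa}, and we take the canonical cover of this family. The table is the part $g\ge6$ of the list in \cite{Bayle}, and the last assertion is \cite[Theorem~1.4]{JR}.
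\end{proof}

Our table differs from \cite[Table~1]{Nasu} in two places: Bayle's family of genus $8$ is included, and $\PP^1\times S_4$, which has degree $24$, is listed with $g=7$.

\subsection{Fixed points and contractions}

\begin{lem}\label{lem:lefschetz}
Let $V$ be a normal projective variety with $H^i(V,\OO_V)=0$ for $i>0$, and $\sigma$ an involution with finitely many fixed points. Let $L$ be a Weil divisor with $\sigma^*L\sim L$ which is Cartier at the fixed points. Then $H^i(V,\OO_V(2L))\ne0$ for some $i$.
\end{lem}

\begin{proof}
Linearize $\OO_V(L)$ and give $\OO_V(2L)$ the induced linearization. Near each fixed point this sheaf is equivariantly isomorphic to $\OO_V$. By the Lefschetz formula \cite{BFQ}, the alternating sum of the traces of $\sigma$ on the cohomology of a linearized coherent sheaf is a sum of local terms at the fixed points. So it has the same value for $\OO_V(2L)$ as for $\OO_V$, namely $1$.
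\end{proof}

We also use the following special case of \cite[Theorem~5.1]{AW}.

\begin{thm}\label{thm:AW}
Let $f:V\to T$ be a contraction of a terminal $3$-fold with fibers of dimension at most $2$. If $L$ is an $f$-ample Cartier divisor and $K_V+2L\equiv_f0$, then $L$ is $f$-free.
\end{thm}

\section{Del Pezzo models of the canonical cover}\label{sect:models}

Here we prove Theorem~\ref{thm:main2}. We fix $X$ as in that theorem and put
$$
\LL:=\pi^*H^0(X,\OO_X(1))\subset H^0(Y,-K_Y).
$$
A section of $-K_Y$ is a rational section of $-K_V$ on any normal $3$-fold $V$ birational to $Y$.

\begin{dfn}
A {\em model} is a normal projective $\mathbb Q$-Gorenstein $3$-fold $V$ with an involution $\sigma$ and an equivariant birational map to $Y$, such that the elements of $\LL$ are regular sections of $-K_V$ with no common divisorial zero. It is a {\em del Pezzo model} of degree $d$ if $-K_V\sim2A$ for a nef and big Cartier divisor $A$ with $A^3=d$.
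\end{dfn}

A $\mathbb Q$-Gorenstein $3$-fold obtained from a model by an equivariant birational map which extracts no divisor is again a model. Whenever a model $V$ is given, we take $M$ to be the zero divisor on $Y$ of a {\em general} $\eta\in\LL$, and put $\Omega=1/\eta$. The zero divisor of $\eta$ on $V$ is then the birational transform $M_V$ of $M$.

\begin{lem}\label{lem:model}
Let $V$ be a model.
\begin{enumerate}
\item $V$ has canonical singularities, and $M_V$ is a Du Val surface with minimal resolution $\nu:M\to M_V$. The action of $\sigma$ on $M_V$ is free.
\item If $V$ is terminal, then $\sigma$ has finitely many fixed points, and $K_V$ is Cartier at them.
\item Suppose that $K_V$ is Cartier. There is a divisor $D\ge0$ on $S$ with $(M_V/\sigma)|_S\sim H+D$, such that every section of $-K_Y$ is regular on $V$ and its pull-back by $\nu$ vanishes on $\pi^*D$. Moreover $H^0(X,\OO_X(1))$ is the space of all sections of $\OO_{V/\sigma}(M_V/\sigma)$ whose pull-backs to $S$ vanish on $D$.
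\item Suppose in addition that $M_V$ is singular at a smooth point $x$ of $V$. Then all elements of $\LL$ vanish to order at least $2$ at $x$, and $2\Gamma_x\le D$, where $\Gamma_x\subset S$ is the reduced image of $\nu^{-1}(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The discrepancies of $(V,M_V)$ and of $(Y,M)$ are both given by the orders of $\Omega$. So $(V,M_V)$ is canonical. Hence $V$ is canonical and $M_V$ is normal \cite[Proposition~5.51]{KM}. By adjunction, the minimal resolution of $M_V$ carries an effective $\mathbb Q$-divisor $\Delta$ with $K+\Delta\equiv0$. Since this surface is birational to a $K3$ surface, $\Delta=0$. Thus the resolution is $M$, and $M_V$ is Du Val. A fixed point on $M_V$ would give a fixed point or an invariant tree of rational curves on $M$.

(2) Near a fixed point, the anti-invariant form $\Omega$ generates $\omega_V$. At a smooth fixed point the eigenvalues of $\sigma$ are therefore $(-1,-1,-1)$ or $(-1,1,1)$. In the second case $\Omega^{\otimes2}$ descends to a form with a pole along the image of the fixed divisor. This is impossible because $(X,S)$ is canonical. As $V$ has isolated singularities, the fixed locus is finite.

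(3) Let $\eta'$ be a section of $-K_Y$ and $G$ a prime divisor on $V$. Choose $\eta''\in\LL$ which does not vanish on the center of $G$ in $Y$. Then $\eta'=(\eta'/\eta'')\eta''$ is regular along $G$. Since $\LL$ generates $\OO_Y(M)|_M$, we obtain an equivariant homomorphism $\OO_Y(M)|_M\to\nu^*\OO_V(M_V)$. Let $\pi^*D$ be its zero divisor. The space in the last assertion contains $H^0(X,\OO_X(1))$ and has dimension at most $1+h^0(S,H)=g+1$, so the two spaces agree.

(4) Let $p:U\to Y$ and $r:U\to V$ be a common resolution. Consider the components of one-dimensional fibers of $r$ which are not contracted by $p$. They move in finitely many families of dimension at most $1$. Each imposes at least two conditions on $\LL$, because $\LL$ defines a finite morphism on $Y$. So the general $M$ contains none of their images. Since $\nu$ contracts a curve to $x$, the point $x$ lies in the finite set over which $r$ has two-dimensional fibers. Vanishing to order $2$ at a given point of this set is a linear condition on $\LL$. If it holds for a general element, it holds for all. Finally, $\pi^*D$ is the common zero divisor of the pull-backs of $\LL$ by $\nu$, so $2\Gamma_x\le D$.
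\end{proof}

Suppose that $V$ is a model with $-K_V\sim2A$, where $A$ is Cartier. The class of $A$ is invariant, as $\Pic V$ has no torsion. We write $A$ also for a divisor on $S$ with $\pi^*A=\nu^*A$. Then
\begin{equation}\label{eqn:2A}
H+D\equiv2A,\qquad (A^2)_S=(A^3)_V.
\end{equation}
If $A$ is nef on $S$, then $M_V$ is nef. By Lemma~\ref{lem:halving}~(3), $V$ is then a del Pezzo model of even degree $d\ge4$.

We say that a variety with involution is {\em $G\mathbb Q$-factorial} if its invariant Weil divisors are $\mathbb Q$-Cartier. For the equivariant minimal model program we refer to \cite[\S2.2]{KM}, and for pairs with a linear system as boundary to \cite{Alexeev}.

\begin{lem}\label{lem:system}
There are a terminal $G\mathbb Q$-factorial $3$-fold $W$ with an equivariant crepant birational morphism to $Y$, and an invariant linear system $\Lambda$ on $W$ without fixed components, such that $(W,\Lambda)$ is canonical, $\Lambda$ is big, and $K_W+\Lambda$ is not pseudo-effective.
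\end{lem}

\begin{proof}
{\em Case 1: $Y$ is not terminal} (cf.~\cite[Lemma~5.2]{Prokhorov}). Then $Y$ has a point $P$ which is not cDV. Let $\Lambda$ consist of the members of $|-K_Y|$ through $P$ and $\sigma P$. It contains the pull-backs of the hyperplane sections of $X$ through $\pi(P)$. As $X$ is not a cone, $\Lambda$ defines a generically finite map. Its base scheme is the reduced orbit of $P$: if $\sigma P=P$ this holds because $-K_Y$ is very ample, and otherwise because $\pi$ is \'etale at $P$.

Let $W\to Y$ be an equivariant terminal $G\mathbb Q$-factorial modification, and denote the birational transform of $\Lambda$ by the same letter. After equivariant flops we may assume that $\Lambda$ is nef over $Y$. There is a crepant divisor over $P$, so $-(K_W+\Lambda)$ is linearly equivalent to a nonzero effective divisor. It remains to show that $(W,\Lambda)$ is canonical.

By \cite[(2.10), (2.11)]{Reid}, one of the following blow-ups of $P$ is normal and crepant: the ordinary blow-up; the blow-up with weights $(2,1,1,1)$ of an equation $x^2+f_{\ge4}(y,z,t)$; or the blow-up with weights $(3,2,1,1)$ of an equation $x^2+y^3+yf_{\ge4}(z,t)+f_{\ge6}(z,t)$. In the first two cases $\mathfrak m_P$ becomes invertible. In the third it becomes the product of an invertible ideal and the maximal ideal of one smooth point, namely the point $z=t=0$ of the exceptional divisor. Perform these blow-ups at $P$ and $\sigma P$, and take a terminal $\mathbb Q$-factorial modification $W'$ of the result. The base scheme of $\Lambda$ on $W'$ consists of at most two reduced smooth points. So $\Lambda$ is nef on $W'$, and $(W',\Lambda)$ is canonical. Now $W$ and $W'$ are isomorphic in codimension one, and $K+\Lambda$ is nef over $Y$ on both. By the negativity lemma the two pairs have the same discrepancies.

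{\em Case 2: $Y$ is terminal.} By Theorem~\ref{thm:terminal}, $X$ is terminal, so $g\ge7$. We choose an invariant class $F\in\Pic Y$ and put $L:=-K_Y-F$.

For $g=9,13$ we take $F=L=-K_Y/2$. For $g=7,8,10$ the $3$-fold $Y_t$ has one, two or four obvious fibrations over $\PP^1$ into del Pezzo surfaces of degree $6$ (of degree $4$ for $\PP^1\times S_4$), and $\sigma$ permutes them. It cannot exchange two of them. Otherwise it would fix a curve in the base of the conic bundle $Y_t\to\PP^1\times\PP^1$ which they define, and would have a fixed point in each fiber over that curve. Let $F$ correspond to the fiber of one such fibration. Then $F|_M=\pi^*E$, where $E^2=0$ and $2H.E$ is the degree of the fiber. Since $\phi(H)\ge3$, this degree is $6$ and $H.E=\phi(H)$. As $H$ is ample, $E$ is the class of a half pencil. Also $L^3=4g-22>0$.

We check that $H-E$ is nef. It is effective. If it is not nef, there is a $(-2)$-curve $R$ with $b:=E.R>a:=H.R\ge1$. The Gram determinant of $H,E,R$ is then
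$$
18+6ab-H^2b^2\le18-6b-6b^2<0,
$$
contrary to the Hodge index theorem.

Thus in all cases $L|_M$ is nef and big of square at least $8$, and it is free by Lemma~\ref{lem:K3}. We have $H^1(M,-F-nM)=0$ for $n\ge0$. Descending induction on $n$ gives $H^1(Y,-F)=0$, so the sections of $L$ on any anticanonical surface extend to $Y$. In particular the base locus of $|L|$ misses the ample divisor $M$. It is therefore finite, and $L$ is nef and big.

Suppose that $y$ is a base point. A general anticanonical surface through $y$ is Du Val. On its minimal resolution $|L|$ has the form \eqref{eqn:SD}, with $2a-2\ge8$. Then $L.\Gamma=a-2>0$, so $\Gamma$ maps onto a base curve of $|L|$, a contradiction. Hence $|L|$ is free, and its pull-back to a small equivariant $G\mathbb Q$-factorialization $W$ has the required properties.
\end{proof}

\begin{lem}\label{lem:mmp}
There are a terminal $G\mathbb Q$-factorial model $V$, an equivariant contraction $f:V\to T$ with $\dim T\le2$ and relative invariant Picard number $1$, and an effective $f$-ample Cartier divisor $L$ with invariant class, such that $K_V+2L\equiv_f0$ and $K_V$ is Cartier along $L$.
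\end{lem}

\begin{proof}
Run the equivariant $(K_W+\Lambda)$-minimal model program. Following \cite{Alexeev}, we show inductively that each $3$-fold is terminal and that $\Lambda$ has no base point at a non-Gorenstein point. Let $V_i\dashrightarrow V_{i+1}$ be a step. An exceptional divisor $G$ over $V_{i+1}$ whose center lies in the locus where the step is not an isomorphism satisfies
\begin{equation}\label{eqn:discrepancy}
a(G;V_{i+1},\Lambda)>a(G;V_i,\Lambda)\ge0
\end{equation}
by \cite[Lemma~3.38]{KM}. So $V_{i+1}$ is terminal. Let $x$ be a point of index $r>1$ in that locus. Some divisor $G$ over $x$ has discrepancy $1/r$ \cite{Kawamata93}, and $r\Lambda$ is Cartier at $x$ \cite[Corollary~5.2]{Kawamata88}. If $x$ were a base point, we would get $a(G;V_{i+1},\Lambda)\le0$, contrary to \eqref{eqn:discrepancy}.

Since $K_W+\Lambda$ is not pseudo-effective, the program ends with a contraction $f:V\to T$ of fiber type, and $V$ is a model. A general member $L$ of $\Lambda$ lies in the Gorenstein locus, so it is Cartier \cite[Lemma~5.1]{Kawamata88}. It is big, hence $f$-ample. The divisor $L':=-K_V-L$ is also $f$-ample, so $L'\equiv_fcL$ with $c>0$.

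If $c>1$, then $-2L-K_V=L'-L$ is $f$-ample. By Kawamata-Viehweg vanishing, $R^if_*\OO_V(-2L)=0$ for $i>0$, and this also holds for $i=0$. This contradicts Lemma~\ref{lem:lefschetz}, which applies by Lemma~\ref{lem:model}~(2). If $c<1$, the same argument applies to $-2L'$. Hence $c=1$.
\end{proof}

Theorem~\ref{thm:main2} follows from Lemma~\ref{lem:model} and the next proposition.

\begin{prop}\label{prop:delpezzo}
There is a del Pezzo model $V$ which either has degree $4$, or is an equivariant $\PP^1$-bundle over $\FF_0$ or $\FF_2$ belonging to {\rm (a)} or {\rm (c)} of Definition~\ref{dfn:datum}.
\end{prop}

\begin{proof}
We start from $f:V\to T$ and $L$ as in Lemma~\ref{lem:mmp}.

{\em Step 1: $\dim T=0$.} We have $H^i(V,-2L)=0$ for $i<3$. By Lemma~\ref{lem:lefschetz} and Serre duality, $H^0(V,K_V+2L)\ne0$. So $-K_V\sim2L$, and $V$ is a terminal Fano $3$-fold and a del Pezzo model of even degree $d\ge4$. The system $|M_V/\sigma|$ on $V/\sigma$ is free, because its trace on $S$ is complete and has $\phi\ge2$. Hence $\sigma$ acts freely on some smooth anticanonical surface, and Theorem~\ref{thm:terminal} applies to $V$ with genus $2d+1$. It gives $d=4$ or $6$. If $d=6$, then $\Pic V\simeq\Pic(\PP^1)^3$ has invariant rank at least $2$, a contradiction. So $d=4$.

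{\em Step 2: divisibility by $2$.} Suppose that $V$ is a terminal model with an equivariant contraction $f$ onto $T=\PP^1$ or $\FF_n$, that $\sigma$ acts trivially on $\Pic T$, and that $K_V+2L\sim f^*N$ for an invariant $f$-ample Cartier class $L$. For every $N'\in\Pic T$ we have
$$
H^i(V,-2(L+f^*N'))^\vee\simeq H^{3-i}(T,N+2N').
$$
By Lemma~\ref{lem:lefschetz}, no class congruent to $N$ modulo $2$ is acyclic. But $\OO_{\PP^1}(-1)$ is acyclic, and so are $-e$, $-s$ and $-s-e$ on $\FF_n$. Hence $N$ is divisible by $2$, and $-K_V\sim2A$ for an $f$-ample Cartier divisor $A$.

{\em Step 3: $\dim T=1$.} Here $T=\PP^1$, and a general fiber $F$ is a quadric with $L^2.F=2$. The divisor $K_V+2L$ is trivial on the generic fiber and numerically $f$-trivial. So it is linearly equivalent to an integral divisor $\sum c_tf^*(t)$ with $c_t\in\mathbb Q$. Each $c_tf^*(t)$ is Cartier along the Gorenstein surface $L$, and Riemann-Roch gives
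$$
\chi(\OO_L(c_tf^*(t)))-\chi(\OO_L)=-\tfrac12c_t(K_V+L).L.F=c_t.
$$
Thus $c_t\in\mathbb Z$, and Step 2 gives $-K_V\sim2A$.

Write $\nu^*F=\pi^*E$. Then $E$ is nef, $E^2=0$ and $A.E=2$. By Lemma~\ref{lem:halving}~(2), a curve of $M$ on which $A$ is negative would be mapped into a fiber of $f$, where $A$ is ample. So $A$ is nef, and $V$ is a del Pezzo model of even degree $d\ge4$.

The bundle $\EE:=f_*\OO_V(A)$ has rank $4$, and degree $d-2$ because $\chi(V,A)=d+2$. By Theorem~\ref{thm:AW}, there is a finite birational morphism from $V$ onto a quadric bundle $V'\subset\PP(\EE)$. Since $A^3=d$, the equation of $V'$ is a section of $(\operatorname{Sym}^2\EE)(4-d)$. Its discriminant has degree $2(d-2)+4(4-d)=12-2d$, so $d\le6$. If $d=6$, then $V=V'$ is smooth over $\PP^1$, and the two rulings define two classes in $\Pic V$. As the relative invariant Picard number is $1$, the involution exchanges the rulings. Then it fixes a conic in an invariant fiber, contrary to Lemma~\ref{lem:model}~(2). So $d=4$.

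{\em Step 4: $\dim T=2$, the base.} No divisor is mapped to a point, since $V$ is $G\mathbb Q$-factorial of relative invariant Picard number $1$. By Theorem~\ref{thm:AW}, locally over $T$ two sections of $L$ define a finite birational morphism to $T\times\PP^1$. Hence $V=\PP(f_*\OO_V(L))$. The surface $T$ is smooth and rational, and $\sigma$ has finitely many fixed points on it, since it has a fixed point on every invariant fiber.

Let $h:T\to T_0$ be an equivariant minimal model. By \cite[Theorem~1.4]{BB}, a minimal involution of a rational surface which fixes no curve acts on some $\FF_n$ and preserves a ruling. So $T_0=\FF_n$, and $\sigma$ acts trivially on $\Pic T_0$. The map from $V$ to $\PP((h_*f_*\OO_V(L))^{\vee\vee})$ extracts no divisor. We replace $V$ by this smooth model and $T$ by $T_0$. Step 2 gives $-K_V\sim2A$. Thus $V=\PP(\EE)$, where $\EE=f_*\OO_V(A)$ and $\det\EE=-K_T$.

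The morphism $q:=f\circ\nu:M\to T$ has degree $2$, and the discriminant of $M_V$ is a section $\delta$ of $-2K_T$. The invariant class $q^*s$ has square $-2n$, so $n$ is even. Suppose that $n>0$. If $\delta$ vanished on $s$, then $M_V\cap f^{-1}(s)$ would contain a unique horizontal curve, which would be invariant, smooth and rational. So $-K_T.s\ge0$, that is $n=2$, and $M_V$ is \'etale over $s$. In this case $q^*s=\pi^*R_0$ for a $(-2)$-curve $R_0$ on $S$.

Put $e_1=e$, and put $e_2=s$ on $\FF_0$ and $e_2=s+e$ on $\FF_2$. Let $b=e_1+e_2=-K_T/2$. Define $E_i$ on $S$ by $\pi^*E_i=q^*e_i$, and put $B=E_1+E_2$. Then
\begin{equation}\label{eqn:Ei}
E_i^2=0,\qquad E_1.E_2=1,\qquad A.E_i=\det\EE.e_i=2 .
\end{equation}

{\em Step 5: $A$ is nef.} Let $C\subset S$ be an irreducible curve with $A.C<0$. It suffices to show that $C.E_1=C.E_2=0$, for then $q$ contracts $\pi^{-1}(C)$, while $A$ is $f$-ample. For $T=\FF_0$ this is Lemma~\ref{lem:halving}~(2).

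For $T=\FF_2$ we have $A.R_0=0$, so $D.R_0=-H.R_0<0$. Since $D.E_1\le1=R_0.E_1$, we get
\begin{equation}\label{eqn:R0}
D=R_0+D',\qquad D'\ge0,\qquad D'.E_1=0,\qquad D'.R_0=2-H.R_0\le1 .
\end{equation}
In particular $R_0$ is not a component of $D'$. As $C\ne R_0$, we have $2C\le D'$. Hence $C.E_1=C.R_0=0$, as required.

So $V$ is a del Pezzo model. Since $A.B=4$ and $B^2=2$, we have $d\le8$, with equality only if $A\equiv2B$.

{\em Step 6: the bundles of degree $8$ and $6$.} Let $d=8$. Then $H^0(T,\EE(K_T))=H^0(M,\pi^*A+q^*K_T)=H^0(M,\OO_M)$. A generator of this space vanishes at no point of $T$. So $\EE$ is an extension of $\OO_T$ by $\OO_T(-K_T)$, which splits because $H^1(T,-K_T)=0$. This is case (a).

Let $d=6$. Then $\mathcal F:=\EE(-b)$ has $c_1=0$ and $c_2=0$, so $\chi(\mathcal F)=2$. As $h^2(\mathcal F)=h^0(\mathcal F(K_T))\le h^0(\mathcal F)$, the bundle $\mathcal F$ has a section. We obtain an exact sequence
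$$
0\to\OO_T(N)\to\mathcal F\to\mathcal I_\Xi(-N)\to0,
$$
where $N\ge0$ and $\Xi$ is finite of length $N^2$. The class $A-f^*(b+N)$ is effective. Intersecting it with $A^2$ gives $b.N\le1$. By the Hodge index theorem $N^2=0$. Thus $\Xi$ is empty and $N\in\{0,e_1,e_2\}$. The group $H^1(T,2N)$ vanishes, except for $T=\FF_2$ and $N=e_2$, where it has dimension $1$. On $\FF_2$ the split bundles with $N\ne0$ are excluded, because $\mathcal F|_s=\EE|_s$ is nef. The remaining bundles give exactly the $3$-folds in (c).
\end{proof}

\section{The classification}\label{sect:classification}

We now prove Theorem~\ref{thm:main1}. For part (1) it remains to control the singularities of $M_V$, which we do by lowering the degree of the model.

\begin{lem}\label{lem:lower}
Let $V$ be a del Pezzo model of degree $d$.
\begin{enumerate}
\item If $M_V$ is singular at a smooth point of $V$, then there is $N\ge0$ on $S$ such that $2N\le D$, $A-N$ is nef and $4\le(A-N)^2\le d-2$.
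\item If there is $N\ge0$ such that $2N\le D$, $A-N$ is nef and $(A-N)^2=4$, then there is a model $V'\subset\PP^5$ which is a complete intersection of two quadrics \eqref{eqn:quadrics}, and on which the elements of $\LL$ are quadrics of the same form.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{lem:model}~(4), we can apply Lemma~\ref{lem:halving}~(3) to $A-\Gamma_x$ and $D-2\Gamma_x$. This gives $N\ge\Gamma_x$. Since $|\pi^*A|$ is free, $h^0(\pi^*(A-N))<h^0(\pi^*A)$. So $(A-N)^2<d$.

(2) Since $H^0(V,-A)=H^1(V,-A)=0$, we have $H^0(V,A)=H^0(M,\pi^*A)$. The subspace $U:=H^0(M,\pi^*(A-N))$ defines an equivariant rational map $\psi:V\dashrightarrow\PP^5$. By Lemmas~\ref{lem:halving}~(3) and \ref{lem:K3}, it maps $M$ birationally onto a normal complete intersection $\overline M$ of three quadrics \eqref{eqn:quadrics}.

Each of these quadrics pulls back to a section of $2A$ vanishing on $M_V$, that is, to a multiple of $\eta$. They do not all pull back to zero, because the rationally connected variety $V$ cannot dominate a $K3$ surface. So we may assume that $\psi^*Q_1=\psi^*Q_2=0$ and $\psi^*Q_3=\eta$. Let $V'=(Q_1=Q_2=0)$. This complete intersection has the normal surface $\overline M$ as an ample Cartier divisor, so it is regular in codimension one. Hence it is normal and irreducible.

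By Lemma~\ref{lem:model}~(3), a section of $-K_Y$ restricts on $M$ to an element of $H^0(\pi^*(2A-2N))$, and this space is a quotient of $\operatorname{Sym}^2U$. As $\eta=\psi^*Q_3$, every section of $-K_Y$ is a quadratic form in $U$. Since $-K_Y$ is very ample, $\psi$ is birational onto $V'$. On $V'$ the only pole of $\Omega$ is a simple pole along $\overline M\in|-K_{V'}|$, so the divisor of $\eta$ is $\overline M$. Every $\eta'\in\LL$ equals $(Q'/Q_3)\eta$ for an invariant quadric $Q'$. Thus it is regular on $V'$, and $\overline M$ is not a common zero of $\LL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
(1) The terminal case of genus $6$ is contained in Theorem~\ref{thm:terminal}. Otherwise, by Lemma~\ref{lem:model}~(3), it is enough to find a model $V$ such that $(V,\sigma,M_V)$ satisfies (I) or (II). We start with the model of Proposition~\ref{prop:delpezzo}.

Suppose that $d=8$. If $M_V$ is smooth, we are in case (II)(a). In any case $M_V$ misses the invariant section $\Sigma\in|A+f^*K_T|$, because $-K_V|_\Sigma$ is trivial. The midpoints of the fibers of $M_V\to T$ form an invariant section of the affine bundle $V\setminus\Sigma$. This identifies $V\setminus\Sigma$ with the total space of $-K_T$, with a linear action of $\sigma$, in such a way that
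\begin{equation}\label{eqn:double}
M_V=(w^2=\delta),
\end{equation}
where $w$ is the fiber coordinate.

Assume that $M_V$ has a singular point $x$. It lies on $w=0$, so $f(x)\ne f(\sigma x)$. If $T=\FF_2$, these two points are not on $s$. Let $\widetilde T$ be their blow-up, and put $\widetilde V=\PP(\OO\oplus\OO(-K_{\widetilde T}))$. The involution lifts to $\widetilde V$. If $u,v$ are coordinates at $f(x)$, then $u,v/u,w/u$ are coordinates on $\widetilde V$. So the only divisors on $\widetilde V$ which are not divisors on $V$ are those of the ordinary blow-ups of $x$ and $\sigma x$. They have discrepancy $2$, and $M_V$ has multiplicity $2$ at these points. By Lemma~\ref{lem:model}~(4), $\widetilde V$ is a model. The class $-K_{\widetilde T}$ is nef, being the sum of the transforms of the members of $|b|$ through $f(x)$ and through $f(\sigma x)$. Thus $\widetilde V$ is a del Pezzo model of degree $6$ as in (b), and we replace $V$ by it.

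Suppose that $d=6$, so that $V$ is as in (b) or (c). If $M_V$ is smooth, we are in case (II). If not, Lemma~\ref{lem:lower}~(1) shows that the hypothesis of Lemma~\ref{lem:lower}~(2) holds. For $d=4$ it holds with $N=0$.

We may therefore assume that $V\subset\PP^5$ and $M_V$ are given by quadrics \eqref{eqn:quadrics}. By Lemma~\ref{lem:lower}~(1), every singular point $x$ of $M_V$ is singular on $V$. Let $\Gamma_x$ be the reduced image in $S$ of $\nu^{-1}(x)$. Since $\Gamma_x^2=-2$ and $A.\Gamma_x=0$, the Hodge index theorem gives
$$
10\le H^2\le\tfrac14(8-A.D)^2-\tfrac12(H.\Gamma_x)^2 .
$$
So $H.\Gamma_x\le3$, and $\Gamma_x$ has at most three components. Suppose that it has three. Then $A.D=0$, so $D$ is supported on the exceptional curves, and $D$ has degree $-1$ on each curve of the chain $\Gamma_x$. This forces the coefficients $3/2,2,3/2$, which is absurd. So $x$ is of type $A_1$ or $A_2$, and we are in case (I).

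(2) We first show that $V$ is normal and rationally connected. This is clear in case (II). In case (I), $V$ is normal as in the proof of Lemma~\ref{lem:lower}. It is cDV along $M_0$, hence canonical outside a finite set. So a general hyperplane section is a Du Val del Pezzo surface, and two general points of $V$ lie on a rational surface.

In case (I), near a singular point of $M_0$ the $3$-fold $V$ is a hypersurface double point, and $M_0$ is a hyperplane section of multiplicity $2$. Blow up these points on $V$. The strict transform of $M_0$ is then a Cartier divisor. It is smooth, because one blow-up resolves $A_1$ and $A_2$. Let $\Gamma\subset S$ be the sum of the exceptional curves; in case (II) put $\Gamma=0$. We have $\Gamma\le D$, since $H$ is ample. Taking the quotient by $\sigma$ and resolving away from $S$, we obtain in both cases a smooth $3$-fold $Z'$ birational to $Z$, which contains $S$ with normal bundle $H+D-\Gamma$.

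Now blow up the subscheme $D-\Gamma\subset S\subset Z'$. Its ideal is locally $(t,\varphi)$, where $t$ is an equation of $S$. The strict transform of $S$ lies in the smooth chart $t=\varphi t'$, where it is given by $t'=0$. So it is isomorphic to $S$ and has normal bundle $H$. Resolving away from it, we get a smooth rationally connected $3$-fold $Z''\supset S$ with $\OO_S(S)=H$.

Since $H^1(\OO_{Z''})=0$ and $H^1(S,nH)=0$, induction gives $H^1(Z'',nS)=0$ for $n\ge0$. Hence the ring $R=\bigoplus_nH^0(Z'',nS)$ satisfies
\begin{equation}\label{eqn:ring}
R/(t)=\bigoplus_nH^0(S,nH),
\end{equation}
where $t\in R_1$ defines $S$. In particular $|S|$ is free and $\dim R_1=g+1$. The space of sections which defines the projection contains $R_1$ and has dimension at most $g+1$, so it equals $R_1$.

The morphism $Z''\to\PP^g$ embeds the scheme-theoretic preimage $S$ of the hyperplane $t=0$. It is therefore a closed immersion over a neighborhood of this hyperplane. So it is birational onto its image $X$, and $S$ is a hyperplane section of $X$. A cone over $S$ is birational to $S\times\PP^1$, which is not rationally connected, so $X$ is not a cone. If $S$ is projectively normal, then the normal ring $R$ is generated in degree $1$ by \eqref{eqn:ring}, and $X$ is projectively normal.
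\end{proof}

\begin{rmk}\label{rmk:small}
For the data obtained in the proof of (1), the divisor $D$ has small degree. In case (I) the Hodge index theorem gives $8-A.D=H.A\ge7$, so $A.D\le1$. In case (II) we have classes $E_1,E_2$ satisfying \eqref{eqn:Ei}, pulled back from $\FF_0$ or $\FF_2$. In (a) we have $A\equiv2(E_1+E_2)$. In (b) and (c) we put $E_3:=A-E_1-E_2$, so that $E_3^2=0$ and $E_3.E_1=E_3.E_2=1$. In all cases $D.E_i=4-H.E_i\le1$. Hence $A.D\le4$ in (a), and $A.D\le3$ in (b) and (c).
\end{rmk}

\section{The genus of Enriques-Fano $3$-folds}\label{sect:genus}

We begin with the two new genera.

\begin{ex}[$g=16$]\label{ex:16}
The $3$-fold $V$ in (a) with $T=\FF_2$ is a crepant resolution of $\PP(1,1,2,4)$. Let
$$
\sigma(u_0:u_1:v:w)=(u_0:-u_1:-v:-w),
$$
and let $M_0\subset V$ be given by $w^2=\delta(u_0,u_1,v)$, where $\delta=v^4+\cdots$ is a general invariant form of degree $8$. This is a smooth double cover of $\FF_2$. The involution has four fixed points on $\FF_2$ and exchanges the two sheets over each of them, so it acts freely on $M_0$.

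Let $R_0\subset S$ be the $(-2)$-curve over $s$, and take $D=R_0$. Then $H\equiv8E_1+3R_0$, and
$$
H^2=30,\qquad H.R_0=2,\qquad H.E_1=3 .
$$
No curve is orthogonal to both $E_1$ and $R_0$, so $H$ is ample. Every half pencil $E\not\equiv E_1$ has $H.E\ge8$. Thus $\phi(H)=3$, and Theorem~\ref{thm:main1}~(2) gives an Enriques-Fano $3$-fold $X_{16}\subset\PP^{16}$.

Explicitly, $X_{16}$ is the image of $\PP(1,1,2,4)$ under $w^2-v^4$ and the $16$ invariant monomials of degree $8$ other than $w^2$ and $v^4$. In other words, it is the projection of $\PP(1,1,2,4)/\sigma\subset\PP^{17}$ from a general point of its singular line.
\end{ex}

\begin{ex}[$g=12$]\label{ex:12}
Let $V=\PP^1\times\FF_2$. Let $\sigma$ act by $(y_0:y_1)\mapsto(y_0:-y_1)$ on $\PP^1$, and as in Example~\ref{ex:16} on $\FF_2$. It has eight fixed points. The invariant anticanonical sections $y_i^2u_j^4$ and $y_i^2v^2$ have no common zero. So a general invariant section defines a smooth $K3$ surface $M_0$ on which $\sigma$ acts freely.

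This surface meets $\PP^1\times s$ in two disjoint copies of $s$, whose image in $S$ is a $(-2)$-curve $R_0$. Take $D=R_0$. Then $H\equiv4E_1+2E_3+R_0$, where $E_3$ is a half pencil coming from the factor $\PP^1$. We have $E_1.E_3=E_1.R_0=1$ and $E_3.R_0=0$, so
$$
H^2=22,\qquad H.R_0=2,\qquad H.E_1=3,\qquad H.E_3=4 .
$$
No curve is orthogonal to all of $E_1,E_3,R_0$, since these classes span the image of $\Pic V$. So $H$ is ample. Every other half pencil has degree at least $6$, so $\phi(H)=3$. We obtain an Enriques-Fano $3$-fold of genus $12$.
\end{ex}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
The genera $6,\dots,10,13,17$ occur by \cite{Bayle,Prokhorov} (see also \cite{Martello}), and $12,16$ occur by the examples above. We always have $g\ge6$.

Let $X$ have genus $g\ge11$, so that $H^2\ge20$. We may assume that $X$ is linearly normal, and we use the datum found in the proof of Theorem~\ref{thm:main1}~(1). By \eqref{eqn:2A} we have $H^2\le4d$, so the datum is of type (II).

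{\em Case} (a). Here $H+D\equiv4B$, and $H^2=32-8B.D+D^2$. Write $D=\varepsilon R_0+D'$, where $\varepsilon=0$ for $\FF_0$, and $\varepsilon=1$ for $\FF_2$ as in \eqref{eqn:R0}. By \eqref{eqn:double} the morphism $M\to T$ is finite, so $B$ is positive on every curve other than $R_0$. Since $(H.B)^2\ge40$, we have $B.D'=8-H.B\le1$.

If $D'=0$, then $g=17-\varepsilon$. Otherwise $D'$ is an irreducible curve $C$ with $B.C=1$, and $C^2\in\{0,-2\}$ by the Hodge index theorem. If $\varepsilon=1$, then $C.E_1=0$ and $B\equiv2E_1+R_0$, so $C.R_0=1$. For both values of $\varepsilon$ we get $D^2=C^2$, and $g=13$ or $12$.

{\em Cases} (b) {\em and} (c). Here $H^2=24-4A.D+D^2$. Since $(H.A)^2\ge6H^2\ge120$, we have $A.D=12-H.A\le1$. If $A.D=1$, then $H^2=20$ and $D^2=0$, contrary to $\phi(A)\ge2$. So $A.D=0$, and every component $R$ of $D$ is a $(-2)$-curve orthogonal to $A$.

Write $A=E_1+E_2+E_3$ as in Remark~\ref{rmk:small}. An isotropic class $E$ with $A.E=2$ is orthogonal to some $E_i$, hence numerically equal to it. So the reflection in $R$ permutes the $E_i$. It does not fix all of them, because an invariant ample class of $V$ restricts to an ample class in their span. Hence $R\equiv E_i-E_j$ for some $i\ne j$. Thus $D$ lies in a negative definite lattice of type $A_2$, which does not represent $-4$. Since $D^2=H^2-24\ge-4$, we get $D^2=0$ or $-2$, and $g=13$ or $12$.

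This excludes $g=11,14,15$ and $g\ge18$. The cases found are collected in Table~\ref{table:large}.

Finally let $g=16$. Then $V$ is as in (a) with $T=\FF_2$, and $D=R_0$. The group $\operatorname{Aut}\FF_2$ is connected, so the involution of $\FF_2$ is conjugate to an element of the standard torus. The only involution in this torus with finitely many fixed points is $(u_0:u_1:v)\mapsto(u_0:-u_1:-v)$. After scaling $w$ in \eqref{eqn:double}, the two components of $\pi^*R_0$ are the curves $w=\pm v^2$ over $s$. They are exchanged by $\sigma$, so $\sigma^*w=-w$. The projection depends only on $V$, $\sigma$ and these two curves. Hence $X\simeq X_{16}$.
\end{proof}

\begin{table}[h]
\caption{Del Pezzo data for $g\ge11$}\label{table:large}
\begin{tabular}{|c|l|l|}
\hline
$g$ & $V$ & $D$\\ \hline
$17$ & (a), $T=\FF_0$ & $0$\\
$16$ & (a), $T=\FF_2$ & $R_0$\\
$13$ & (a) & $\varepsilon R_0+C$, with $A.C=2$ and $C^2=0$\\
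$13$ & (b), (c) & $0$\\
$12$ & (a) & $\varepsilon R_0+C$, with $A.C=2$ and $C^2=-2$\\
$12$ & (b), (c) & $A.D=0$ and $D^2=-2$\\ \hline
\end{tabular}
\end{table}

\begin{rmk}
Several authors allow $S$ to be any ample Cartier divisor on $X$ (cf.~\cite{Prokhorov,CDGK,Karzhemanov}). We have not classified this larger class, and Corollary~\ref{cor:genus} does not extend to it, even for $g\ge6$. Indeed, take $D=E_1+2R_0$ in Example~\ref{ex:16}. Then $H\equiv7E_1+2R_0$ is ample, with $H^2=20$ and $\phi(H)=2$. The ring $R$ in \eqref{eqn:ring} defines a normal polarized $3$-fold of genus $11$ which contains $S$ and is not a generalized cone.
\end{rmk}

\begin{question}
Does Theorem~\ref{thm:main1}~(1) have an analogue when $H$ is only ample, if one also allows del Pezzo $3$-folds of degree $2$ and excludes specializations of the $3$-folds of Bayle and Sano?
\end{question}

\end{document}
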